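\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[letterpaper,margin=1.3in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\sU}{\mathcal U}
\newcommand{\sR}{\mathcal R}
\newcommand{\sA}{\mathcal A}
\newcommand{\sN}{\mathcal N}
\newcommand{\sE}{\mathcal E}
\newcommand{\fr}{\mathfrak r}
\newcommand{\lt}{\mathsf t}
\newcommand{\ep}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\inj}{\mathrm{inj}}
\DeclareMathOperator{\rmax}{rmax}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\begin{document}

\title{A negatively curved three-manifold with singular Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
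We construct a closed three-manifold of negative sectional curvature whose Ricci flow becomes singular in finite time. The initial metric is hyperbolic outside an embedded ball. We also give two applications of the construction: a compactly supported, negatively curved perturbation of hyperbolic three-space whose Ricci flow is not immortal, and a proof that the scalar curvature hypothesis in Perelman's pseudolocality theorem cannot be dropped.
\end{abstract}

\noindent Mathematics Subject Classification code(s): \textbf{53E20} \emph{Ricci flows}.

\section{Introduction}

In \cite{Ham82}, Hamilton proves that the normalized Ricci flow on a closed three-manifold of positive Ricci curvature exists for all time and converges to a space form. The first half of the corresponding statement in negative curvature would be
\begin{equation}\label{question}
M^3\text{ closed and }\sec_g<0\quad\Longrightarrow\quad\text{the Ricci flow from $g$ exists for all time.}
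\end{equation}
Negative curvature is not a preserved condition in dimension three, and Chow--Hamilton \cite{CH} introduced the cross curvature flow as an alternative for this class of metrics. Several results are nevertheless consistent with \eqref{question}. There is no topological reason for a singularity, and Bamler \cite{Bamler} shows that every Ricci flow with surgery is eventually smooth. Hyperbolic metrics are stable, by Ye \cite{Ye} in the closed case and by Schn\"urer--Schulze--Simon \cite{SSS} on hyperbolic space. Long-time existence holds for rotationally symmetric, asymptotically hyperbolic metrics without minimal spheres, by Bahuaud--Woolgar \cite{BW}, and for warped products of a circle over a closed aspherical surface, by Lott--Sesum \cite{LS}.

In the other direction, Farrell--Ontaneda \cite{FO} find pinched negatively curved metrics in dimensions $n>10$ whose flow does not converge to a negatively curved Einstein metric. Their argument does not decide whether the flow exists for all time. To our knowledge \eqref{question} has remained open, and the purpose of this work is to show that it is false. We prove the following.

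\begin{thm}\label{main}
There are a closed hyperbolic three-manifold $M$ and a smooth metric $g$ on $M$ of negative sectional curvature, equal to the hyperbolic metric outside an embedded ball, such that the Ricci flow starting from $g$ becomes singular in finite time.
\end{thm}

We make some remarks on the proof before turning to the applications.

\begin{itemize}
\item In the ball, the metric is a warped product $h+f^2d\theta^2$ over a hyperbolic half-plane. The function $f$ is convex and vanishes on the axis of rotation. The flow stretches the base, so that the $\theta$-circles become short compared with $\sqrt t$. We choose $f$ so that it then grows more slowly near one segment of a geodesic than near the rest of it. This leaves a deep and narrow pocket in the base.
\item Where the circles are short, the axis advances into the base with speed comparable to $1/f$, like the tip of a cigar soliton. We tune one parameter so that the axis reaches the pocket while the pocket is narrow. A sphere of small area then encloses the pocket, and this forces a singularity. Retracting cigars are used as timing devices in dimension two by Giesen--Topping \cite{GT}.
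\item The pocket is shown to be narrow by bounding its area and converting area into length. The pointwise lower bound for the scalar curvature is too weak here, and we replace it by an integral identity, the Gauss--Bonnet formula. The same exchange, with an $L^{n/2}$ curvature bound, is made by Martens in \cite[Section 2]{Martens}. The estimates for least areas are those of Hamilton \cite{Ham95,Ham99}.
\item The proof is by contradiction within an explicit one-parameter family. It does not identify the singular member of the family, and the metrics are far from pinched.
\end{itemize}

Our first application is the corresponding statement on hyperbolic space.

\begin{thm}\label{complete}
There is an $O(2)$-invariant metric of negative sectional curvature on $\Hy^3$, equal to the hyperbolic metric outside a compact set, whose complete bounded curvature Ricci flow has finite maximal time of existence.
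\end{thm}

The second concerns Perelman's pseudolocality theorem \cite[Theorem 10.1]{P1}. That theorem bounds the curvature for a definite time, given an almost Euclidean isoperimetric inequality and a lower bound on the scalar curvature. The second hypothesis is needed.

\begin{cor}\label{pseudo}
For every $\ep>0$ there is a complete metric of bounded curvature on $\R^3$ in which every bounded smooth domain satisfies the sharp Euclidean isoperimetric inequality, and whose Ricci flow blows up before time $\ep$.
\end{cor}

We leave two questions open.

\smallskip
\noindent\textbf{Question 1:} Does every closed hyperbolic three-manifold carry a metric as in Theorem \ref{main}?

\smallskip
\noindent\textbf{Question 2:} Can the first singularity be chosen to be a nondegenerate neckpinch?
\smallskip

The paper is organized as follows. Section \ref{localsection} contains local estimates for warped product flows and the evolution of least areas. In section \ref{proofsection} we prove Theorem \ref{main}, Theorem \ref{complete} and Corollary \ref{pseudo}, in that order.

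\section{Local estimates for warped products}\label{localsection}

A \emph{warped flow} is a Ricci flow $g(t)=h(t)+f^2d\theta^2$, with $f=e^v$, on $\sU\times\R$. Here $\Sigma$ is a surface, $\sU\subset\Sigma\times I$ is relatively open, and the slices $\sU_t$ decrease with $t$. We write $B_t$, $d_t$, $|\cdot|$ and $K$ for balls, distance, area and Gauss curvature in $(\sU_t,h(t))$. The \emph{clearance} $\fr(x,t)$ is the supremum of the radii of relatively compact balls about $x$ in $\sU_t$. It is lower semicontinuous. The local estimates of Shi, Perelman and Chen quoted below use only that the relevant balls are relatively compact, so they apply to warped flows.

With $\Box=\partial_t-\Delta_{g(t)}$, we have
\begin{equation}\label{warped}
\partial_th=-2Kh+2\nabla^2v+2\,dv\otimes dv,\quad \Box v=0,\quad
\partial_tdA=(-2K+\Delta_hv+|\nabla v|^2)\,dA.
\end{equation}
The function $S=2K-|\nabla v|^2$ and the gradient of $v$ satisfy (see \cite{List,LS})
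\begin{equation}\label{riccati}
\Box S\ge S^2,\qquad \Box|\nabla v|^2\le-2|\nabla v|^4 .
\end{equation}
We let $\theta$ range over $\R$ in Lemmas \ref{areatocurv}--\ref{locality}, so that their constants do not depend on the size of $f$.

\begin{lem}[Curvature from Area]\label{areatocurv}
Suppose that for $t\in[0,t_*]$, $t_*\le\Lambda$, we have $\fr(x,t)\geq r$ and $|B_t(x,r)|\ge\Lambda^{-1}$, and that $K\ge-\Lambda$ and $|\nabla v|^2\le\Lambda$ on $B_t(x,r)$. Then for $r'<r$ we have $|\Rm|\le C(\Lambda,r,r')/t$ on $B_t(x,r')$.
\end{lem}

\begin{proof}
Bishop--Gromov in the base and the bound on $\nabla v$ give a lower bound for the volume ratios of all small three-dimensional balls over $B_t(x,\frac{r+r'}2)$. If the lemma failed, Perelman's point picking (\cite[\S10.1]{P1}, see also \cite[Lemma 2.1]{ST}) would give a complete nonflat ancient flow of bounded curvature and Euclidean volume growth. Such a flow has nonnegative curvature by \cite[Corollary 2.4]{Chen}. This contradicts \cite[Proposition 11.4]{P1}.
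\end{proof}

\begin{lem}[Persistence]\label{persistence}
For every $a>0$ there is $\ep>0$ with the following property. Suppose that $|\Rm|\le1$ and $|\nabla v|\le1$ on $B_0(x,1)$, that $|B_0(x,1)|\ge a$, and that $\fr(x,t)\ge1$ for $t\in[0,t_*]$, where $t_*\le\ep$. Then $|\Rm|\le2$ on $B_t(x,\frac12)$ for $t\in[0,t_*]$.
\end{lem}

\begin{proof}
We follow the scheme of \cite[Theorem 3.6]{Chen}. Work on the largest time interval on which the conclusion holds. There $|B_t(x,\frac12)|\ge c(a)$, and $\Box d_t(x,\cdot)\ge-C$ outside $B_t(x,\frac14)$ by \cite[Lemma 8.3]{P1}. Localizing \eqref{riccati} with a cutoff function of $d_t(x,\cdot)$, as in \cite[Proposition 2.1]{Chen}, gives $S\ge-C$ and $|\nabla v|^2\le C$ on $B_t(x,0.9)$. Lemma \ref{areatocurv} now gives $|\Rm|\le C/t$ on $B_t(x,0.8)$.

By \cite[Theorem 3.1]{Chen}, a local $C/t$ bound together with bounded initial curvature gives a uniform interior bound. Thus $|\Rm|\le C$ on $B_t(x,0.7)$. The maximum principle for a cutoff of $|\Rm|^2$ gives $|\Rm|^2\le1+Ct$ on $B_t(x,\frac12)$. For small $\ep$, the interval is therefore all of $[0,t_*]$.
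\end{proof}

The next lemma says that a long noncollapsed strip retains bounded geometry for a long time.

\begin{lem}[Long Strips]\label{strips}
Given $\Lambda,R\ge2$, there are $N$ and $C$ with the following property. Suppose that for $t\in[s,s']$, $s'\le\Lambda s$, we have $\fr(x,t)\ge N\sqrt s$, and that $K\ge-\Lambda/t$ and $|\nabla v|\le t^{-1/2}$ on $B_t(x,N\sqrt s)$. Suppose also that $|B_s(x,r\sqrt s)|\ge rs/\Lambda$ for $1\le r\le N$. Then for $t\in[2s,s']$,
\[
|\Rm|\le C/s\ \text{ on }B_t(x,R\sqrt s),\qquad |B_t(x,\sqrt s)|\ge s/C .
\]
Moreover, at any point of $B_t(x,N\sqrt s)$ we have $\partial_td_t(x,\cdot)\le C(\Lambda)(d_t+\sqrt s)/s$.
\end{lem}

\begin{proof}
Scale so that $s=1$. The last assertion follows by integrating \eqref{warped} along a minimizing geodesic. Put $R_t=R_1e^{C'(t-1)}$ and $\xi=(R_t-d_t(x,\cdot))_+$, where $R_1\ge2$. If $C'=C'(\Lambda)$ is large, then $\partial_t\xi\ge1\ge|\nabla v||\nabla\xi|$ on $B_t(x,R_t)$.

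The Fiala--Hartman inequality \cite[Chapters 4 and 5]{SST} states that $\int K\xi\,dA\le2\pi R_t$. Hence
\[
\frac d{dt}\int\xi\,dA\ge-2\int K\xi\,dA\ge-4\pi R_t .
\]
Initially $\int\xi\,dA\ge R_1^2/(4\Lambda)$. So $|B_t(x,R_t)|\ge1$ for all $t$, provided $R_1=R_1(\Lambda)$ is large. Now apply Bishop--Gromov and Lemma \ref{areatocurv}.
\end{proof}

We will compare warped flows with explicit models over very long time intervals. For two flows $g$ and $\bar g$, put
\[
\sN=|g-\bar g|^2+t\,|\Gamma-\bar\Gamma|^2+t^2|\Rm-\overline{\Rm}|^2 .
\]

\begin{lem}[Locality]\label{locality}
Let $\bar g(t)$, $t\in[t_0,t_*]$ with $t_0>0$, be a complete warped flow on $\Sigma\times\R$. Assume that $|\nabla^j\overline{\Rm}|\le At^{-1-j/2}$ for $j\le6$, that $|\nabla\bar v|\le At^{-1/2}$, and that $\inj\ge\sqrt t/A$. There are $C_1,\kappa>0$, depending only on $A$, with the following property. Let $\Phi$ be a locally Lipschitz function on $\Sigma\times[t_0,t_*]$ and let $g(t)$ be a warped flow defined on $\{\Phi\ge0\}$. Suppose that:
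\begin{enumerate}[(a)]
\item $|\nabla\Phi|_{\bar g}\le At^{-1/2}$, and $\partial_t\Phi\le-C_1/t$ on $\{\Phi\ge0\}$;
\item the clearance of $g$ is at least $\sqrt t$ on $\{\Phi\ge0\}$;
\item at time $t_0$, the scale-invariant $C^6$ distance from $g$ to $\bar g$ is at most $e^{-\Phi}/C_1$ on $\{\Phi\ge0\}$.
\end{enumerate}
Then $\sN\le C_1e^{-\kappa\Phi}$ on $\{\Phi\ge C_1\}$.
\end{lem}

\begin{proof}
Let $\sE(x,t)$ be the average of $\sN$ over the $\bar g(t)$-ball of radius $\sqrt t$ about $x$. We prove by induction on time that on $\{\Phi\ge C'\}$,
\begin{equation}\label{induction}
\sE\le C'e^{-\Phi},\qquad \sN\le C'e^{-\kappa\Phi},\qquad |\nabla^j\Rm|\le C't^{-1-j/2}\quad(j\le3).
\end{equation}
Here $C'=C'(A)$ and $C_1\gg C'$. Fix a small $\ep=\ep(A)$ and a time $s'$. Put $s=\max\{t_0,s'/(1+\ep)\}$ and $\Phi'=\Phi(\cdot,s')$.

Use (c) if $s=t_0$. Otherwise use \eqref{induction} at time $s$ and the inequality $\Phi(\cdot,s)\ge\Phi'+C_1\log(1+\ep)$. In either case, at time $s$ and on $\{\Phi'\ge C\}$, the quantities $\sE e^{\Phi'}$ and $\sN e^{\kappa\Phi'}$ are as small as we wish. By (b), Lemma \ref{persistence} bounds the curvature by $C/s$ on $\{\Phi'\ge C\}\times[s,s']$, after increasing $C$.

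Shi's estimates, applied on this interval and the preceding one, bound the derivatives of the curvature. At $t_0$ we use the version with initial derivative bounds \cite[Theorem 14.16]{Chowetal}. It follows that $\sN\le C$ on the same set. None of these constants depends on $C'$.

Kotschwar's inequalities for the difference of two Ricci flows \cite[Section 1]{Kot} now give
\[
\frac d{dt}\int\sN\phi^2\,dV\le C\int\sN\,\big(\phi^2/t+|\nabla\phi|^2\big)\,dV
\]
for time-independent cutoff functions $\phi$ supported in this set. Take $\phi^2=\phi_0^2\exp(-A'd_{\bar g(s)}(x,\cdot)/\sqrt s)$. Here $\phi_0$ passes from $0$ to $1$ as $\Phi'$ passes from $C$ to $C+1$, and $A'$ is large enough to dominate both the volume growth and $|\nabla\Phi'|$. We obtain $\sE(x,t)\le Ce^{-\Phi'(x)}$ for $t\in[s,s']$.

The tensors $\Rm-\overline{\Rm}$ and $\nabla\Rm-\bar\nabla\overline{\Rm}$ are uniformly Lipschitz at the scale $\sqrt s$. The second equals $\bar\nabla(\Rm-\overline{\Rm})+(\Gamma-\bar\Gamma)*\Rm$. Testing against bump functions therefore bounds both pointwise by a fixed power of $\sE$. Integrating the evolution equations of $g-\bar g$ and $\Gamma-\bar\Gamma$ in time gives $\sN\le Ce^{-\kappa\Phi'}$, for a fixed $\kappa$. This is \eqref{induction} at time $s'$.
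\end{proof}

Finally we recall Hamilton's estimate for least areas (\cite[\S12]{Ham95}, \cite[\S11]{Ham99}).

\begin{lem}[Least Areas]\label{hamilton}
Let $g(t)$ be a Ricci flow on a closed three-manifold with scalar curvature $\sR\ge-\frac3{2t}$. Let $\Gamma$ consist of one null-homotopic embedded loop, or of two disjoint such loops. Let $A(t)$ be the infimum of the areas of discs, respectively annuli, spanning $\Gamma$. Then, in the sense of upper right derivatives,
\[
A'\le\frac3{4t}A+\int_\Gamma|\mathbf k|-2\pi\chi ,
\]
where $\mathbf k$ is the curvature vector of $\Gamma$, and $\chi=1$ for discs and $\chi=0$ for annuli.
\end{lem}

\begin{proof}
By the solution of the Plateau--Douglas problem \cite{Jost}, the infimum is attained by a branched minimal disc, annulus or pair of discs $F$. The area of this fixed map has derivative $-\int_F(\frac12\sR+\sec(TF))$. The Gauss equation gives $\sec(TF)\ge K_F$. Gauss--Bonnet with branch points gives $\int_FK_F\ge2\pi\chi-\int_\Gamma|\mathbf k|$.
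\end{proof}

The same computation applies to branched minimal spheres, with no boundary term and with $\chi=2$.

\section{Proof of results}\label{proofsection}

\subsection{Proof of Theorem \ref{main}}\hfill

\medskip
We choose a small absolute constant $\alpha>0$, then a small $\delta>0$, and then a large $\tau$. Constants $C$ and $c$ may depend on $\alpha$, but not on $\delta$, $\tau$, or the parameters $L$ and $k$ below. Constants $C_\delta$ and $c_\delta$ may also depend on $\delta$. The notation $o(\cdot)$ refers to $\tau\to\infty$. Put
\[
\eta=\alpha^2,\qquad T=e^{2\tau},\qquad U=(1-\eta)\tau,\qquad Z=e^{\eta\tau},
\]
so that $Ze^U=\sqrt T$. The free parameter is
\[
L\in[L_0,L_1],\qquad L_0=e^{\tau/5},\quad L_1=e^{(1/2-\alpha/4)\tau},
\]
and we write $\beta=1/L$.

\subsubsection{The initial metrics}\hfill

\smallskip
Write the hyperbolic plane as $h_0=d\rho^2+\cosh^2\!\rho\,dz^2$. The \emph{axis} is the geodesic $\{z=-4L\}$. Let $\Sigma=\{z>-4L\}$, and let $r$ be the distance to the axis. Then $\Hy^3$ is $h_0+\sinh^2\!r\,d\theta^2$ with $\theta\in\R/2\pi\mathbb Z$. The curvature operator of $h_0+f^2d\theta^2$ has the blocks $-1$ and $-\nabla^2f/f$. So it is negative off the axis precisely when $\nabla^2v+dv\otimes dv>0$.

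For an interval $I=[z_0-l,z_0+l]$, define $d_I^\pm$ by
\[
\sinh d^\pm_I=\frac{\pm\cosh l\,\sinh\rho-\cosh\rho\,\cosh(z-z_0)}{\sinh l}.
\]
This is the signed distance to a geodesic, so it is convex where it is nonnegative. It is increasing in $I$ and negative for $z\notin I$. For $z\in I$ at distance at least $1$ from $\partial I$, it equals $\pm\rho$ up to an error $O(e^{-\dist(z,\partial I)})$ in every $C^j$.

Let $\chi$ be smooth and convex, with $\chi=0$ on $(-\infty,0]$, $\chi'=1$ on $[1/\tau,\infty)$ and $|\chi^{(j)}|\le C_j\tau^{j-1}$. Put $w_I=\chi(d_I^+)+\chi(d_I^-)$. Let $\rmax$ be a regularized maximum. It is smooth, convex and nondecreasing in each variable, and equals the maximum when its arguments differ by at least $1$. Define
\[
\psi=\rmax\Big(\alpha\big(w_{[-2L,-\delta Z]}+w_{[\delta Z,2L]}\big),\ \alpha U+\tau\big(w_{[-2L,2L]}-U\big)\Big).
\]
This function is smooth, convex, nonnegative and $\tau$-Lipschitz. It vanishes for $|z|\ge2L$, and hence for $r\le2L$. By convexity, $\partial_r\psi\ge0$.

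Choose $\phi$ on $[0,\infty)$ with $\phi(x)=\sinh x$ near $0$, $\phi(x)=e^x$ for $x\ge2$, and $\phi''>0$ for $x>0$. Put $f=L\phi(r/L)e^\psi$. For $r\le2L$ the curvature is negative by direct computation, including on the axis. For $r\ge2L$ we have $v=\log L+\beta r+\psi$. So $\nabla^2v\ge\beta\nabla^2r$ and $\partial_rv\ge\beta$, and the curvature is again negative.

We now make the metric hyperbolic outside a compact set.
\begin{itemize}
\item For $r\ge2L$, replace $v$ by $\rmax(v,2\tau(r-10L))$. This changes nothing for $r\le10L$, and gives a function of $r$ alone for $r\ge30L$.
\item Beyond $r=30L$, lower the slope to $\frac12$ while keeping $v''+(v')^2>0$. Then take the regularized maximum with $\log\sinh r$.
\item The function $f$ now equals $\sinh r$ for large $r$. It depends only on $r$ over the complement of a bounded segment of the axis. There we interpolate linearly between $f$ and $\sinh r$, slowly enough along the axis to keep the curvature negative.
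\end{itemize}
The result is an $O(2)$-invariant, negatively curved metric $g_L$ on $\Hy^3$. It depends continuously on $L$ and satisfies $|\Rm|\le C\tau^2$ and $|\nabla f|^2\le1+C\tau^2f^2$.

We start all flows at the time $t_0=c_0\tau^{-2}$, where $c_0$ is a small absolute constant. Then $\sR\ge-\frac3{2t}$ along the flows, and their curvature is at most $C\tau^2$ up to time $2t_0$.

Put $w(\rho)=\chi(\rho)+\chi(-\rho)$, $\alpha_1=\alpha$ and $\alpha_2=0$. The two \emph{models} are the warped products over the whole hyperbolic plane with
\[
v=\log L+4+\beta z+V_i,\qquad
V_i=\beta\log\cosh\rho+\rmax\big(\alpha_iw,\ \alpha U+\tau(w-U)\big).
\]
For $z\ge-2L$ we have $r=z+4L+\log\cosh\rho+O(e^{-L})$. So on $\{|z|\le L,\ |\rho|\le2\tau^2\}$, up to errors smaller than $e^{-\delta Z/2}$ in $C^6$,
\begin{equation}\label{agree}
\begin{cases}
g_L\text{ agrees with model 1 where }|z|\ge2\delta Z\text{ or }|\rho|\ge U+2,\\
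g_L\text{ agrees with model 2 where }|z|\le\delta Z .
\end{cases}
\end{equation}

It remains to close up. By Andreev's theorem \cite{Andreev}, for each $k$ there is a compact hyperbolic dodecahedron with one dihedral angle $\pi/k$ and all others right. Its reflection group is residually finite. So it has an orientation-preserving normal subgroup of finite index whose quotient $M_k$ is a manifold of injectivity radius at least $k$. The dihedral group of order $2k$ acts on $M_k$. On a ball of radius $k$ it acts as the standard subgroup of $O(2)$.

For large $k$ we insert $g_L$ in this ball, and obtain an invariant negatively curved metric $g_{k,L}$ on $M_k$. We will show:
\begin{equation}\label{goal}
\text{for all large $k$, the flow of some $g_{k,L}$ does not exist on all of $[t_0,2T]$.}
\end{equation}
Assume instead that for infinitely many $k$ these flows exist on $[t_0,2T]$ for every $L\in[L_0,L_1]$. We consider only such $k$.

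\subsubsection{The model flows}\hfill

\smallskip
The models are invariant under $\rho\mapsto-\rho$, and under translation in $z$ combined with a rescaling of $\theta\in\R$. By Shi's theorem and uniqueness \cite{CZ}, their flows have the form
\[
h=ds^2+e^{2u}d\tilde z^2,\qquad v=\log L+4+\beta\tilde z+V,\qquad \tilde z=z+\zeta .
\]
Here $u,V,\zeta$ are even functions of $\rho$ depending on $t$, $\zeta(0,t)=0$, and $s$ is the signed distance to $\{\rho=0\}$. We write $u_*,V_*$ for the values at $\rho=0$, and put
\[
y=\tilde z/Z,\qquad \mu(t)=(T/t)^{\eta/4},\qquad \tau_t=\tfrac12\log t .
\]

\begin{claim}\label{models}
Both model flows exist on $[t_0,T]$. The functions $u$ and $V$ increase with $|\rho|$, and the following hold.
\begin{enumerate}[(a)]
\item $|\nabla^j\Rm|\le C_jt^{-1-j/2}$, $\inj\ge c\sqrt t$, $|\partial_tV|\le C/t$, and $|\nabla V|^2\le|\nabla v|^2\le\frac{1+\tau^{-2}}{2t}$.
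\item $\mu|\nabla y|\le Ct^{-1/2}$ and $\mu|\partial_ty|\le e^{-\tau/20}/t$.
\item $V\ge\alpha_iu-C$ and $u\le U+V/\tau+C$.
\item $\min\{(1-\frac\eta2)\tau_t-2\tau^{2/3},\,U-C\}\le u_*\le\tau_t+C\log\tau$.
\item $V_*\le2\alpha\tau_t+3\tau^{2/3}$. In model 2, also $V_*\le\alpha\tau/10$.
\item Each segment $\{y=\mathrm{const},\ V\le A\tau\}$ has length at most $C(A)\,\tau(1+\sqrt t)$.
\end{enumerate}
\end{claim}

\begin{proof}
Put $n=u_s$, $p=V_s$ and $m=\beta e^{-u}$. In the frame $\partial_s,\,e^{-u}\partial_z$, the Hessian of $v$ has entries $p_s$, $-nm$, $np$, and $K=-n_s-n^2$. Let $D_t=\partial_t-(n+p)\partial_s$. This is the time derivative after a reparametrization of $\rho$ fixing $0$. Then \eqref{warped} becomes
\begin{gather*}
D_tu=u_{ss}+m^2,\qquad D_tV=V_{ss}+m^2-\beta\zeta_t,\\
D_t\,ds=(n^2+p^2)\,ds,\qquad (\zeta_t)_s=2m(p-n)e^{-u}.
\end{gather*}
Hence $X=(n,p)$ satisfies
\begin{equation}\label{Xeq}
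D_tX=X_{ss}-(|X|^2+2m^2)X .
\end{equation}
Thus $n,p\ge0$ for $\rho\ge0$, and $|X|^2\le\frac1{2t}$.

We work on the maximal interval on which $m_*:=\beta e^{-u_*}\le e^{-\tau/10}t^{-1/2}$. From \eqref{Xeq},
\[
(D_t-\partial_s^2)|X_s|^2\le8m^2|X|^2|X_s|,\qquad (D_t-\partial_s^2)|X|^2\le-2|X_s|^2 .
\]
The maximum principle for $t^3|X_s|^2+Ct^2|X|^2$ gives $|X_s|\le C/t$. This bounds the curvature, and (a) follows from Shi's estimates. The constants in (a) do not depend on $\alpha$.

For a linear combination $\sigma$ of $u$ and $V$ with nonnegative coefficients,
\begin{equation}\label{integral}
\frac d{dt}\int_0^\infty e^{-\sigma}ds=\int_0^\infty e^{-\sigma}\big(|X|^2-\sigma_s^2-(D_t-\partial_s^2)\sigma\big)\,ds .
\end{equation}
With $\sigma=u/\tau$ this gives $\int_0^\infty e^{-u/\tau}ds\le C\tau\sqrt{t/t_0}\le C\tau^2\sqrt t$. With $\sigma=u$ it gives $\int_0^\infty e^{-u}ds\ge c$. Together these imply the upper bound in (d), and also
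\[
\int_0^\infty e^{u_*-u}ds\le C\tau^2\sqrt t,\qquad |\zeta_t|\le C\tau^2m_*e^{-u_*}.
\]
Consequently $u$ and $V$ solve the heat equation $D_t=\partial_s^2$ up to errors of size $e^{-\tau/6}/t$. These errors are harmless in what follows.

Next take $\sigma=(u+V)/\tau$. Since $|X|^2\le t^{-1/2}(n+p)=\tau t^{-1/2}\sigma_s$, the right side of \eqref{integral} is at most $C\tau t^{-1/2}$ plus a negligible error. Hence $\int_0^\infty e^{-\sigma}ds\le C\tau(1+\sqrt t)$.

Put $\ell_1=V-\alpha_iu$ and $\ell_2=U-u+V/(\tau+\beta)$. Initially $\ell_1,\ell_2\ge-C$. This persists, which proves (c), and (f) follows from (c) and the last estimate. Initially we also have
\[
\ell_2\le C+C\tau e^{-\ell_1/\sqrt\tau}.
\]
The function $(t/t_0)^{C/\tau}e^{-\ell_1/\sqrt\tau}$ is a supersolution, so this inequality persists with a larger constant. Thus at every point
\begin{equation}\label{dichotomy}
V\le\alpha_iu+\tau^{2/3}\qquad\text{or}\qquad u\ge U-C .
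\end{equation}

Now take $\sigma=\gamma u+V$, where $\gamma=\sqrt{1+\alpha_i^2}-\alpha_i$. By the triangle inequality,
\[
|X|\le\sigma_s+2(\alpha_in-p)_+ .
\]
Initially $(\alpha_in-p)_+$ vanishes for $\rho\ge1/\tau$, and its integral over $\rho\ge0$ is at most $\tau^{-2}$. By \eqref{Xeq} this integral does not increase.

Let $J=\int_0^\infty e^{-\sigma}ds$. The gradient bound gives $J\ge c\sqrt t\,e^{-\sigma(0,t)}$. So \eqref{integral} gives $J'\le C\tau^{-2}J/t$. Therefore $J\le C$ and $\gamma u_*+V_*\ge\tau_t-C$. With \eqref{dichotomy}, this gives the lower bound in (d).

In particular $e^{u_*}\ge c\mu\sqrt t/Z$. This proves (b). It also gives $m_*\sqrt t\le CZ/L$, which improves our assumption on $m_*$. So the estimates hold up to time $T$.

Finally, suppose $\tau_t\le U-\tau^{2/3}$. Then (d) and \eqref{dichotomy} give $V_*\le\alpha_i\tau_t+2\tau^{2/3}$. During the remaining time, $V_*$ increases by at most $C\eta\tau$ by (a), with $C$ independent of $\alpha$. Since $\eta=\alpha^2$, this proves (e).
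\end{proof}

\subsubsection{The symmetric limit}\hfill

\smallskip
Let $L_k\to L$, and let $g_k(t)$ be the flow of $g_{k,L_k}$. We identify the inserted balls with subsets of $\Hy^3$. The limit as $k\to\infty$ is rotationally invariant, but its curvature may blow up near the axis. In the next claim $\tau$ is fixed.

\begin{claim}\label{limit}
After passing to a subsequence, there is a warped flow $g(t)$ on some $\sU\subset\Sigma\times[t_0,2T]$ with $g(t_0)=g_L$, such that $g_k\to g$ locally smoothly on $\sU\times S^1$. It has the following properties.
\begin{enumerate}[(a)]
\item Outside a compact subset of $\overline\Sigma$, the flow is defined for all $t$ and is asymptotic to the hyperbolic flow. For each $\ep>0$, the set $\{f\ge\ep\}$ is closed in $\overline\Sigma\times[t_0,2T]$.
\item For each $\ep>0$ there is $\ep'>0$ with the following property. If $f(x,t)<\ep'$ and $k$ is large, then in $(M_k,g_k(t))$ the circle over $x$ lies within $\ep$ of the axis, and bounds a disc of area and diameter less than $\ep$.
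\item $|\nabla f|^2\le1+\frac{f^2}{2t}$.
\end{enumerate}
\end{claim}

\begin{proof}
The initial metrics have uniformly bounded geometry. So Perelman's noncollapsing and canonical neighborhood theorems \cite[\S4 and Theorem 12.1]{P1} hold uniformly in $k$.

Along any sequence of points leaving every compact subset of $\Hy^3$, the flows converge to the hyperbolic flow. Indeed, pseudolocality \cite[\S10]{P1} extends such convergence by a definite amount of time, and uniqueness \cite{CZ} identifies the limit. We refer to this as the \emph{far-field estimate}.

Put $P_k(x,t)=\sup_{s\le t}|\Rm_{g_k}|(x,s)$. By Perelman's derivative estimates for $\sR$, a bound on $P_k(x,t)$ gives a bound on a coordinate neighborhood of $(x,t)$ of definite size. After passing to a subsequence, $P_k$ is therefore locally bounded on a relatively open set and tends to infinity off it. On this set the flows converge smoothly.

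The set and the limit are $O(2)$-invariant, because the dihedral groups become dense in $O(2)$. Removing the axis gives $\sU$, and the reflections make the limit a warped product.

Suppose $(x_j,t_j)\in\sU$ and $\sR(x_j,t_j)\to\infty$. Let $k_j\to\infty$ sufficiently fast. Rescaled at $x_j$, the manifolds $(M_{k_j},g_{k_j}(t_j))$ subconverge to a time slice $N$ of a $\kappa$-solution. The manifolds $M_k$ are orientable and aspherical, so $N$ is noncompact and contains no projective plane. By Brendle's classification \cite{Brendle}, $N$ is a round cylinder or the Bryant soliton.

The rotation $\sigma$ by $2\pi/k_j$ converges to the identity of $N$. Its orbit through $x_j$ has bounded diameter. Otherwise $N$ would be a cylinder, and some power of $\sigma$ would move the neck at $x_j$ a definite distance along itself. The iterates of this power would form a closed chain of necks, making $M_{k_j}$ a sphere bundle over a circle.

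So the groups $\langle\sigma\rangle$ converge to a compact connected abelian group of isometries of $N$. This group has a fixed point. Taking centers of mass, we find a fixed point of $\sigma$ at bounded distance from $x_j$. It lies on the axis, by the far-field estimate. As $\sigma$ rotates by $2\pi/k_j$ about the axis, $\partial_\theta$ converges near $x_j$ to the generator of a standard rotation of $N$. Hence at $(x_j,t_j)$,
\begin{equation}\label{blowup}
f^2\sR\text{ is bounded},\qquad \Rc(\partial_\theta,\partial_\theta)>0,\qquad \limsup|\nabla f|\le1 .
\end{equation}
The axis and a spanning disc also lie within a bounded multiple of the curvature scale.

If instead $\sR(x_j,t_j)$ stays bounded and $f(x_j,t_j)\to0$, we rescale by $1/f$. The limit is $\R^3$, and the same argument applies. This proves (b). It also shows that $\limsup|\nabla f|\le1$ as $f\to0$.

By \eqref{blowup}, $\partial_t\log f$ is bounded above on $\sU$. A sequence approaching the boundary of $\sU$ either approaches the axis, or consists of points that had unbounded curvature at some earlier times. In both cases $f\to0$. This proves (a).

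For (c), put $Q=|\nabla f|^2-1-f^2/2t$. We have
\[
\Box|\nabla f|^2=-2|\nabla_h^2f|^2-2\langle\nabla|\nabla f|^2,\nabla f\rangle/f,\qquad \Box f^2=-4|\nabla f|^2 .
\]
At a critical point of $Q$ with $Q>0$, the Hessian of $f$ in the direction of $\nabla f$ equals $f/2t$. Substituting gives $\Box Q\le0$ there. We have $Q\le0$ initially, and $\limsup Q\le0$ at infinity and at the boundary of $\sU$. The maximum principle gives (c).
\end{proof}

By (a) and (b), the clearance $\fr(x,t)$ is the limit of the $g_k(t)$-distance from $x$ to the axis. A point whose clearance stays bounded below on $[s,s')$ still lies in $\sU_{s'}$. We use these facts without further comment.

The next claim bounds the speed of the axis, and the size of $f$ near it.

\begin{claim}\label{speed}
There is an absolute constant $C_*$ with the following property. Let $s\le s'\le2s$ and $\lambda\le\sqrt s$. Suppose that $\fr(x,t)\ge\lambda$ and $|\Rm|\le\lambda^{-2}$ on $B_t(x,\lambda)$ for $t\in[s,s']$. Put $\ell=C_*(\lambda+(s'-s)/\lambda)$.
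\begin{enumerate}[(a)]
\item If $f\ge\lambda$ on $B_s(x,R)$, then $\fr(x,s')\ge R-\ell$.
\item If $f(x,s)\ge1$ and $|\nabla v|\le2/\sqrt s$ on $B_s(x,\tau\sqrt s)$, then
\[
f(\cdot,s')\le C_*f(x,s)\exp\big(2(d_{s'}(x,\cdot)+\ell)/\sqrt s\big).
\]
\end{enumerate}
\end{claim}

\begin{proof}
On $M_k$, solve the heat equation starting at time $s$ from the distance to a point $\hat x$ over $x$. The solutions remain $1$-Lipschitz. They subconverge on $\sU\times S^1$ to a $1$-Lipschitz solution $\varphi$, which grows linearly at infinity.

Integrating against a cutoff function at the scale $\lambda$ shows that $\varphi(\hat x,\cdot)$ changes by at most $C\lambda$ in time $\lambda^2$. So $\varphi(\hat x,s')\le C(\lambda+(s'-s)/\lambda)$. For every $a>0$, the function $\exp(\varphi/a+(t-s)/a^2)$ is a supersolution.

(a) Let $W=\omega(v-\log\lambda)$. Here $\omega$ is smooth and nonincreasing, $\omega=1$ on $(-\infty,-\log2]$, $\omega=0$ on $[0,\infty)$, and $\omega''\ge-C\omega$. Claim \ref{limit}(c) gives $\Box W\le C\lambda^{-2}W$. Therefore
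\[
W\le\exp\big((\varphi-R)/\lambda+C(t-s)/\lambda^2\big).
\]
To justify the maximum principle, add a small multiple of $v$ to the subsolution $e^{-C(t-s)/\lambda^2}W$. The function $v$ solves the heat equation and tends to $-\infty$ at the boundary of $\sU$. We conclude that $f>\lambda/2$ on $B_{s'}(x,R-\ell)$, which proves (a).

(b) At time $s$ we have $f\le Cf(x,s)e^{2\varphi/\sqrt s}$. Where $\varphi<\tau\sqrt s$, this follows from the hypothesis. Elsewhere, Claim \ref{limit}(c) gives $f\le(f(x,s)+\sqrt{2s})e^{\varphi/\sqrt{2s}}$, and we use $\sqrt s\le2e^\tau$. Since $\Box f\le0$ and $f$ vanishes at the boundary of $\sU$, the maximum principle gives (b).
\end{proof}

Let $\sA(x,t)$ be the upper limit, as $k\to\infty$, of the least area of a disc in $(M_k,g_k(t))$ spanning the circle over $x$. This circle has total curvature $2\pi|\nabla f|$. If $x'$ is joined to $x$ by a path in $\sU_t$, then
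\[
\sA(x,t)\le\sA(x',t)+2\pi\int f\,ds .
\]
If the path has finite length and leaves every compact subset of $\sU_t$, the term $\sA(x',t)$ can be omitted, by Claim \ref{limit}(b).

\subsubsection{The choice of $L$}\hfill

\smallskip
Put $\lt=\log(t/t_0)$, so that $\lt\le3\tau$. Let $Y$ be either $\tau^4$ or $L/Z$. Using the functions $y$ and $V$ of model 1, define
\begin{align*}
\Phi_0&=\min\{Y(1-\lt/6\tau)-|y|,\ \tau^3-\tau\lt-V\},\qquad \Omega^Y_t=\{\Phi_0(\cdot,t)\ge0\},\\
\Phi_1&=\max\{\mu(|y|-2\delta)-C_2,\ V-C_2(\tau+\lt)\}.
\end{align*}
Using those of model 2, define
\[
\Phi_2=\min\{\mu(\delta-|y|)-C_2,\ \tau^2-C_2\lt-V\}.
\]
The sets $\Omega_t^Y$ are compact discs which decrease with $t$, and they contain $\{\Phi_2\ge0\}$. Since $\mu'=-\eta\mu/4t$, Claim \ref{models} shows that $\min\{\Phi_0,\Phi_1\}$ and $\Phi_2$ satisfy Lemma \ref{locality}(a) if $C_2$ is large. Condition (c) of that lemma follows from \eqref{agree}, since both functions are at most $\tau^3$.

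Suppose that $t_k\to t'\le T$ and
\begin{equation}\label{clear}
\dist_{g_k(t)}(\Omega^Y_t,\text{axis})\ge\sqrt t\qquad\text{for }t\le t_k .
\end{equation}
Then in the limit $\Omega^Y_t\subset\sU_t$ for $t\le t'$, and $\fr\ge\sqrt t$ on $\Omega_t^Y$ for $t<t'$. Lemma \ref{locality} gives, for $t\le t'$,
\begin{equation}\label{control}
\begin{cases}
\sN\le Ce^{-\kappa\min\{\Phi_0,\Phi_1\}}\text{ relative to model 1, on }\{\min\{\Phi_0,\Phi_1\}\ge C\},\\
\sN\le Ce^{-\kappa\Phi_2}\text{ relative to model 2, on }\{\Phi_2\ge C\}.
\end{cases}
\end{equation}
Consider a point with $\Phi_0\ge0$ and $\Phi_1\ge\tau$ at a time $t\ge2t_0$. At time $(1-\ep)t$ it had $\Phi_0\ge\ep\tau/2$. So Lemma \ref{persistence} shows that near such a point $|\Rm|\le C/t$, and $g$ is uniformly equivalent to model 1.

\begin{claim}\label{touch}
Suppose that equality holds in \eqref{clear} at $t=t_k$. Then there is $x\in\Omega_{t'}^Y$ with $|y(x)|\ge Y/2$ and $V(x)\le C\tau$ such that
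\[
f(x,t')\le C\tau\sqrt{t'}/Y,\qquad \sA(x,t')\le Cf(x,t')\sqrt{t'} .
\]
\end{claim}

\begin{proof}
Let $x\in\partial\Omega^Y_{t'}$ be a limit of points nearest to the axis. Then $\fr(x,t')\le\sqrt{t'}$, and $t'>2t_0$. Claim \ref{limit}(c) gives $f(x,t')\le C\sqrt{t'}$. So $V(x)\le C\tau$, and $x$ lies on the part of the boundary where $|y|=Y(1-\lt/6\tau)$.

This part of the boundary moves inward with speed at least $cY/(\tau\sqrt t)$. At the time $s=(1-C\tau/Y)t'$, the ball $B_s(x,10\sqrt s)$ therefore lies in $\{\Phi_0\ge0,\ \Phi_1\ge\tau\}$. On this ball $f\ge cf(x,t')$.

Apply Claim \ref{speed}(a) with $\lambda=c'f(x,t')$, where $c'$ is small enough that $C_*\lambda\le\sqrt s$. We get
\[
\sqrt{t'}\ge9\sqrt s-C_*(t'-s)/\lambda .
\]
This is the first estimate.

Next apply Claim \ref{speed}(b) with $s=t'/2$ and $\lambda=c\sqrt s$. Its hypothesis holds by \eqref{control}, since $Y/\tau\ge\tau^3$. It gives $f\le Cf(x,t')$ on $B_{t'}(x,2\sqrt{t'})$. This ball contains a path from $x$ of length at most $2\sqrt{t'}$ that leaves every compact set. The second estimate follows.
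\end{proof}

Let $x_\pm$ be the points $\rho=0$, $z=\pm\tau^2Z$.

\begin{claim}\label{timing}
There is a convergent sequence $L_k$ for which \eqref{clear} holds with $Y=\tau^4$ and $t_k=T$, and for which the limit flow satisfies
\[
\min\{\sA(x_+,T),\ \sA(x_-,T)\}=o(T).
\]
\end{claim}

\begin{proof}
The function
\[
\mathsf m_k(L)=\min_{t_0\le t\le T}\ t^{-1/2}\dist_{g_{k,L}(t)}(\Omega_t^{\tau^4},\text{axis})
\]
is continuous in $L$. We first show that $\mathsf m_k(L_1)>1$ for large $k$.

If not, the larger regions with $Y=L_1/Z$ have first times $t_k\le T$ at which equality holds in \eqref{clear}. Claim \ref{models}(c) and (d) give $V_*\ge\alpha(\tau_t-\eta\tau)-C$. Since $f(x,t')\ge cL_1e^{V_*}$, Claim \ref{touch} yields
\[
L_1^2\le C\tau Z\,e^{(1-\alpha)\tau+\alpha\eta\tau}.
\]
This is false, because $L_1^2=e^{(1-\alpha/2)\tau}$ and $\eta=\alpha^2$.

Let $L_k$ be the least $L$ with $\mathsf m_k(L)\ge1$. After passing to a subsequence, $L_k\to L$, and either $L_k=L_0$ for all $k$, or $\mathsf m_k(L_k)=1$ for all $k$. Put
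\[
\Theta=LZT^{3/4}e^{5\tau^{2/3}} .
\]
Then $\Theta=o(T)$, because $L\le L_1$. By \eqref{control} and Claim \ref{models}(e), the circles over $x_\pm$ have total curvature at most $CLe^{3\tau^{2/3}}t^{\alpha-1/2}$. So Lemma \ref{hamilton} gives
\begin{equation}\label{transport}
\sA(x_\pm,T)\le(T/t)^{3/4}\sA(x_\pm,t)+\Theta\qquad(t_0\le t\le T).
\end{equation}

In the first case, the path along $\{\rho=0\}$ gives $\sA(x_-,t_0)\le CL_0^2=CT^{1/5}$. The claim follows from \eqref{transport}.

In the second case, Claim \ref{touch} gives a point $x$ and a time $t'$. Join $x$ to $\{\rho=0\}$ along a segment on which $y$ is constant, and then to the nearer of $x_\pm$. Claim \ref{models}(d)--(f) gives
\[
\sA(x_\pm,t')\le C\tau(1+\sqrt{t'})f(x,t')+\tau^CLZe^{3\tau^{2/3}}(t')^{\alpha+1/2}.
\]
The first term is at most $Ct'/\tau$. So \eqref{transport} gives $\sA(x_\pm,T)\le CT/\tau+2\Theta$.
\end{proof}

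From now on we work with this sequence and its limit.

\subsubsection{A short loop in the base}\hfill

\smallskip
Put $H=v-\log L$, and let $x_0$ be the point $\rho=z=0$. Let
\[
\Omega'=\{|z|\le\tau^3Z,\ |\rho|\le U+\tau\}.
\]
On $\partial\Omega'$ we have $\min\{\Phi_0,\Phi_1\}\ge\tau$ at all times up to $T$. By \eqref{control}, Claim \ref{models}(a) and the maximum principle for \eqref{riccati},
\begin{equation}\label{inside}
|\nabla v|^2\le\frac{1+1/\tau}{2t},\qquad K\ge-\frac Ct\qquad\text{on }\Omega'\times[t_0,T].
\end{equation}

\begin{claim}\label{loop}
There are a closed disc $E\subset\Omega'$ and a point $q\in E$ with the following properties at time $T$.
\begin{enumerate}[(a)]
\item $\partial E$ has length at most $C\delta\sqrt T$, and $B_T(q,\sqrt T)\subset E$.
\item $f=e^2f(q)$ on $\partial E$, and $1\le f(q)=o(\sqrt T)$.
\item On the $2\sqrt T$-neighborhood of $\partial E\cup\{q\}$ we have $|\Rm|\le C_\delta/T$, and balls of radius $\sqrt T$ have area at least $c_\delta T$. The $\tau\sqrt T$-neighborhood of this set lies in $\Omega'$.
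\item $\sA(q,T)=o(T)$.
\end{enumerate}
\end{claim}

\begin{proof}
Define $t_1$ by $\delta\mu(t_1)=C_3$, where $C_3$ is large. Then $t_1=c_\delta T\le\delta^2T$.

\smallskip
\emph{Step 1: An area bound up to time $t_1$.} In the coordinates of model 1, let
\[
D_t=\{|y|\le3\delta,\ |\rho|\le U+C_4\}.
\]
If $C_3$ and $C_4$ are large, $\partial D_t$ lies in the first region of \eqref{control} for all $t\le t_1$. Claim \ref{models} gives the following information on the boundary.
\begin{itemize}
\item Its geodesic curvature is at most $Ct^{-1/2}$, and it has four corners.
\item The two edges $|\rho|=U+C_4$ have length at most $C\delta Ze^U=C\delta\sqrt T$.
\item The other two edges have length at most $C\tau(1+\sqrt t)$, and move with speed at most $Ce^{-\tau/20}\sqrt T/t$.
\end{itemize}
Integrate \eqref{warped} over $D_t$. Apply Gauss--Bonnet to $K$, the divergence theorem to $\Delta_hv$, and \eqref{inside} to $|\nabla v|^2$. This gives
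\[
\frac d{dt}|D_t|\le\frac{1+1/\tau}{2t}|D_t|+C\delta\sqrt{T/t}+C\tau(1+t^{-1/2}).
\]
Since $|D_{t_0}|\le C\delta\sqrt T$ and $t_0=c_0\tau^{-2}$, we obtain
\begin{equation}\label{area1}
|D_{t_1}|\le C\delta\tau\sqrt{Tt_1}.
\end{equation}
By Claim \ref{models}(c)--(e), at time $t_1$ we have
\[
H\ge0.9\,\alpha\tau\ \text{ on }\partial D_{t_1},\qquad H(x_0)\le0.11\,\alpha\tau .
\]

\smallskip
\emph{Step 2: Bounded geometry up to time $T$.} Let $\Gamma$ be the segment $\{y=0,\ 0\le\rho\le U+C_4\}$ of model 2 at time $t_1$. We keep $\Gamma$ fixed as a subset of $\Sigma$. It starts at $x_0$ and meets $\partial D_{t_1}$. Its $\sqrt t$-neighborhood lies in the second region of \eqref{control} for $t\le t_1$.

In model 2, $\Gamma$ is a minimizing geodesic at time $t_1$ of length at least $c\tau\sqrt{t_1}$. Its distance from $\partial\Omega'$ is at least $c_\delta\tau^2\sqrt T$ for $t\in[t_1/2,T]$, by the first part of \eqref{control}. So Lemma \ref{strips} applies at every point of $\Gamma$, with $s=t_1/2$ and $s'=T$.

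Thus for each fixed $R$ and all large $\tau$, the $R\sqrt T$-neighborhood of $\Gamma$ has bounded geometry at the scale $\sqrt T$ for $t\in[t_1,T]$. The bounds depend only on $\delta$ and $R$. In particular, $H$ changes there by a bounded amount during this time.

\smallskip
\emph{Step 3: An area bound at time $T$.} By \eqref{inside}, \eqref{area1} and the coarea formula, there is a regular value $a_1\in[0.6\,\alpha\tau,\,0.8\,\alpha\tau]$ of $H(\cdot,t_1)$ whose level set in $D_{t_1}$ has length at most $C\delta\sqrt T$. Take the component of $\{H\le a_1\}$ containing $x_0$, and fill in its holes. This gives a disc $E_1$ in the interior of $D_{t_1}$.

The loop $\partial E_1$ meets $\Gamma$. So it lies in the region of bounded geometry for all $t\in[t_1,T]$. Cover it by at most $C_\delta$ balls of a small radius $c_\delta\sqrt T$, and remove these from $E_1$. Let $E'$ be the component containing $x_0$ of what remains.

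Then $E'$ is a disc. For $t\in[t_1,T]$ its boundary has length at most $C_\delta\sqrt T$, and total absolute curvature, including corners, at most $C_\delta$. Moreover $H\ge0.5\,\alpha\tau$ on $\partial E'$. As in Step 1,
\[
\frac d{dt}|E'|\le\frac{1+1/\tau}{2t}|E'|+C_\delta .
\]
So at time $T$,
\[
|E'|\le C\delta\tau T+C_\delta T\le C\delta\tau T .
\]

\smallskip
\emph{Step 4: The loop.} Apply the coarea formula again, now at time $T$. We find a regular value $a_2\in[0.2\,\alpha\tau,\,0.4\,\alpha\tau]$ whose level set in $E'$ has length at most $C\delta\sqrt T$. Let $E$ be the component of $\{H\le a_2\}$ containing $x_0$, with its holes filled in. Let $q$ be the first point of $\Gamma$ at which $H=a_2-2$.

The loop $\partial E$ meets $\Gamma$, and $|\nabla H|\le T^{-1/2}$ on $\Omega'$. Statements (a)--(c) follow.

For (d), apply Lemma \ref{hamilton} to the annuli spanning the circles over $x_0$ and $x_\pm$. Initially their least area is at most $C\tau^2LZ$. The boundary terms are bounded as in \eqref{transport}; for $x_0$ we use model 2 up to time $t_1$, and Step 2 afterwards. So the least area at time $T$ is at most $C\Theta$. Claim \ref{timing} now gives $\sA(x_0,T)=o(T)$.

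Finally, the part of $\Gamma$ from $x_0$ to $q$ has length at most $C_\delta\tau\sqrt T$, and $f\le Le^{\alpha\tau}$ on it. It therefore adds only $o(T)$ to the area.
\end{proof}

\subsubsection{A small sphere}\hfill

\smallskip
Put $\lambda=f(q,T)/4$. Let $t'>T$ be the first time at which $\min_E\fr\le\delta\sqrt T$, or let $t'=2T$ if there is no earlier such time.

For $t\le\min\{t',(1+c_\delta)T\}$, Lemma \ref{persistence} bounds the curvature by $C_\delta/T$ near $\partial E$ and near $B_T(q,\sqrt T)$. During this time the circle over $q$ has total curvature $o(1)$. By Lemma \ref{hamilton} and Claim \ref{loop}(d),
\[
0\le\sA(q,t)\le o(T)-\pi(t-T).
\]
Hence $t'-T=o(T)$. The metric near $\partial E$ and near $B_T(q,\sqrt T)$ therefore changes by a factor $1+o(1)$ during $[T,t']$. In particular $f\ge\lambda$ on $B_{t'}(q,\sqrt T/2)$, and this ball is disjoint from $\partial E$.

At time $t'$ there is a path from $\partial E$, of length at most $2\delta\sqrt T$, that leaves every compact subset of $\sU_{t'}$. Apply Claim \ref{speed}(b) at its initial point, with $s=T$, $s'=t'$ and the scale $\sqrt{t'-T}$. It gives $f\le C\lambda$ along the path, with $C$ independent of $\delta$.

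So for large $k$, one $\theta$-circle of the torus $\partial E\times S^1$ bounds a disc of area at most $C\delta\lambda\sqrt T$. This disc lies within $3\delta\sqrt T$ of the torus. Cut the torus along the circle, and glue in two oppositely oriented copies of the disc. We obtain a map $F:S^2\to M_k$ with
\begin{equation}\label{smallsphere}
\operatorname{Area}_{g_k(t')}F\le C\delta\lambda\sqrt T .
\end{equation}
The image of $F$ avoids $B\times S^1$, where $B=B_T(q,\sqrt T/10)$. As a cycle, $F$ equals the torus.

Next we show that $B$ is unaffected for a longer time. Let $t''=t'+c_1\lambda\sqrt T$, where $c_1$ is a small absolute constant. As long as $\fr(q,t)>\sqrt T/4$ and $t\le t''$, Lemma \ref{persistence} bounds the curvature near $B$ by $C_\delta/T$. Claim \ref{speed}(a) then gives
\[
\fr(q,t)\ge\sqrt T/2-C_*(\lambda+c_1\sqrt T)>\sqrt T/3 .
\]
So these bounds hold on all of $[t',t'']$. For large $k$, the metric $g_k(t)$ on $B\times S^1$ thus has curvature $o(\lambda^{-2})$ and injectivity radius at least $c\lambda$ throughout this interval.

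Fix such a $k$, and a small disc $\Delta\subset B_T(q,\sqrt T/20)$. Form a closed manifold $M'$ from $M_k$ by replacing $\Delta\times S^1$ with $P\times S^1$, where $P$ is a torus with one hole. Extend the metrics $g_k(t)$ smoothly over $P\times S^1$ in any way. The solid torus $\Delta\times S^1$ is unknotted in a ball, so $\pi_1(M')$ is the free product of $\pi_1(M_k)$ and $\pi_1(P)$.

The map $F$ is homotopically nontrivial in $M'$. To see this, take a curve $\R\to M'$ with the following two ends. One winds forever around an essential loop in $P$. The other winds forever around an essential loop of $M_k$ outside the inserted ball. Both loops have infinite order, so every lift of the curve to the universal cover is proper. The curve has intersection number $\pm1$ with the torus, and hence with $F$. So a lift of $F$ has nonzero intersection number with some lift of the curve.

Let $a(t)$ be the infimum of the areas of homotopically nontrivial spheres in $M'$ at time $t$. It is positive and continuous, and it is attained by a branched minimal sphere \cite{MY}.

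Suppose that a minimizer meets $P\times S^1$. The modified copy of $B\times S^1$ is aspherical, so the minimizer must leave it. It therefore crosses a shell of width $c\sqrt T$. The monotonicity formula, applied in $c\sqrt T/\lambda$ disjoint balls of radius $c\lambda$, gives $a(t)\ge c_2\lambda\sqrt T$. Here $c_2$ is an absolute constant.

Thus, while $a(t)<c_2\lambda\sqrt T$, every minimizer lies where the metric solves the Ricci flow. The sphere case of Lemma \ref{hamilton} then gives
\[
a'\le\frac3{4t}a-4\pi\le-2\pi .
\]
By \eqref{smallsphere}, $a(t')\le C\delta\lambda\sqrt T$. If $\delta$ is chosen so that $C\delta<\min\{c_1,c_2\}$, then $a$ reaches zero before $t''$. This contradiction proves \eqref{goal}, and with it Theorem \ref{main}.\qed

\subsection{Proof of Theorem \ref{complete}}\hfill

\medskip
By \eqref{goal}, for large $k$ there are parameters $L_k$ such that the flow of $g_{k,L_k}$ is singular by time $2T$. Pass to a subsequence with $L_k\to L$. Suppose that the flow of $g_L$ on $\Hy^3$ has bounded curvature on $[t_0,2T]$.

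Suppose the closed flows have uniformly bounded curvature on some interval $[t_0,t]$, with $t\le2T$. Then every pointed limit of them is a complete flow of bounded curvature, starting from $g_L$ or from the hyperbolic metric. By uniqueness \cite{CZ}, their curvature at time $t$ is therefore bounded, for large $k$, by a constant independent of $t$. So the uniform bound extends for a definite further time.

After finitely many steps we pass the time $2T$, which is a contradiction. Hence $g_L$ is the required metric.\qed

\subsection{Proof of Corollary \ref{pseudo}}\hfill

\medskip
The metric of Theorem \ref{complete} is complete and negatively curved, on a simply connected three-manifold. By Kleiner's theorem \cite{Kleiner}, it satisfies the sharp Euclidean isoperimetric inequality. This inequality is scale invariant, and scaling the metric down makes the singular time as small as we wish.\qed

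\begin{thebibliography}{99}

\bibitem{Andreev} E.~M.~Andreev, \emph{On convex polyhedra in Loba\v cevski\u\i\ spaces}, Mat. Sb. \textbf{81} (1970), 445--478.

\bibitem{BW} E.~Bahuaud and E.~Woolgar, \emph{Asymptotically hyperbolic normalized Ricci flow and rotational symmetry}, arXiv:1506.06806.

\bibitem{Bamler} R.~H.~Bamler, \emph{Long-time analysis of 3 dimensional Ricci flow III}, arXiv:1310.4483.

\bibitem{Brendle} S.~Brendle, \emph{Ancient solutions to the Ricci flow in dimension 3}, Acta Math. \textbf{225} (2020), 1--102.

\bibitem{Chen} B.-L.~Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. \textbf{82} (2009), 363--382.

\bibitem{CZ} B.-L.~Chen and X.-P.~Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. \textbf{74} (2006), 119--154.

\bibitem{Chowetal} B.~Chow et al., \emph{The Ricci flow: techniques and applications. Part II}, Amer. Math. Soc., 2008.

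\bibitem{CH} B.~Chow and R.~S.~Hamilton, \emph{The cross curvature flow of 3-manifolds with negative sectional curvature}, Turkish J. Math. \textbf{28} (2004), 1--10.

\bibitem{FO} F.~T.~Farrell and P.~Ontaneda, \emph{A caveat on the convergence of the Ricci flow for pinched negatively curved manifolds}, arXiv:math/0311176.

\bibitem{GT} G.~Giesen and P.~M.~Topping, \emph{Ricci flows with bursts of unbounded curvature}, Comm. Partial Differential Equations \textbf{41} (2016), 854--876.

\bibitem{Ham82} R.~S.~Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982), 255--306.

\bibitem{Ham95} R.~S.~Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry II, International Press, 1995, 7--136.

\bibitem{Ham99} R.~S.~Hamilton, \emph{Non-singular solutions of the Ricci flow on three-manifolds}, Comm. Anal. Geom. \textbf{7} (1999), 695--729.

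\bibitem{Jost} J.~Jost, \emph{Conformal mappings and the Plateau--Douglas problem in Riemannian manifolds}, J. Reine Angew. Math. \textbf{359} (1985), 37--54.

\bibitem{Kleiner} B.~Kleiner, \emph{An isoperimetric comparison theorem}, Invent. Math. \textbf{108} (1992), 37--47.

\bibitem{Kot} B.~Kotschwar, \emph{An energy approach to the problem of uniqueness for the Ricci flow}, Comm. Anal. Geom. \textbf{22} (2014), 149--176.

\bibitem{List} B.~List, \emph{Evolution of an extended Ricci flow system}, Comm. Anal. Geom. \textbf{16} (2008), 1007--1048.

\bibitem{LS} J.~Lott and N.~Sesum, \emph{Ricci flow on three-dimensional manifolds with symmetry}, Comment. Math. Helv. \textbf{89} (2014), 1--32.

\bibitem{Martens} A.~Martens, \emph{Removing scalar curvature assumption for Ricci flow smoothing}, arXiv preprint, 2024.

\bibitem{MY} W.~H.~Meeks and S.-T.~Yau, \emph{Topology of three dimensional manifolds and the embedding problems in minimal surface theory}, Ann. of Math. \textbf{112} (1980), 441--484.

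\bibitem{P1} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{SSS} O.~C.~Schn\"urer, F.~Schulze and M.~Simon, \emph{Stability of hyperbolic space under Ricci flow}, arXiv:1003.2107.

\bibitem{SST} K.~Shiohama, T.~Shioya and M.~Tanaka, \emph{The geometry of total curvature on complete open surfaces}, Cambridge University Press, 2003.

\bibitem{ST} M.~Simon and P.~M.~Topping, \emph{Local control on the geometry in 3D Ricci flow}, arXiv:1611.06137.

\bibitem{Ye} R.~Ye, \emph{Ricci flow, Einstein metrics and space forms}, Trans. Amer. Math. Soc. \textbf{338} (1993), 871--896.

\end{thebibliography}

\end{document}
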